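\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{enumerate}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\h{\mathrm{H}}
\def\B{\mathcal{B}}
\def\vac{\mathbf{1}}
\def\eps{\epsilon}
\def\gbas{\mathcal{G}_{bas}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}

\title{A Noether Theorem for String 2-Group Symmetries\\
of Rational Conformal Field Theories}
\author{Claude}
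\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every continuous symmetry of a rational chiral conformal field
theory is generated by a current: all derivations of a strongly rational vertex
operator algebra are inner. In particular, a theory without currents has a finite
automorphism group. We then determine which central Lie 2-group extensions of a
compact connected Lie group occur as symmetries of holomorphic theories. They are
exactly those of positive level. In the unitary case, an action of a simple,
simply-connected group always extends to the loop group extension that is obtained
by transgression from a positive power of the basic gerbe. The main new idea is
that the obstruction to the existence of a current must vanish because the
Eisenstein series of weight two is not modular.

\medskip
\noindent\textbf{MSC 2020}: Primary 17B69; secondary 22E67, 53C08, 81T40
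\end{abstract}

\section{Introduction}
\label{sec:intro}

Central Lie 2-group extensions of a compact Lie group $G$ by $\B S^1$ are
classified by $\h^4(BG,\Z)$, and so are multiplicative bundle gerbes over $G$
\cite{SP11,Wal12}. The string 2-group corresponds to a generator in the case
$G=\mathrm{Spin}(n)$. Several of its concrete realizations start from a central
extension of the loop group $LG$:
\begin{enumerate}[(i)]
\item The strict models of Baez-Crans-Schreiber-Stevenson \cite{BCSS07} and
Waldorf \cite{Wal12}. In the latter, the extension is the transgression $L\gbas$
of the basic gerbe, equipped with the Mickelsson product.
\item The action on the hyperfinite $\mathrm{III}_1$ factor, due to Stolz-Teichner
\cite{ST04} and Kristel-Ludewig-Waldorf \cite{KLW22}.
\item The twisted sectors of loop group nets, whose class in $\h^4(BG,\Z)$ has
been computed by Bischoff-Karmakar \cite{BK26}.
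\end{enumerate}
Conformal field theory provides a second source of such 2-groups, in which no loop
group is given. If $G$ acts on a holomorphic theory, the twisted sectors carry an
anomaly in $\h^4(BG,\Z)$ \cite{DVVV89,DW90}. For finite $G$ every class occurs
\cite{EG22}. For connected $G$ one would like to know which classes occur, and
whether the loop group is present even though nobody has put it in. In other
words, does the \emph{transgression} of the anomaly act on the theory?

Both questions depend on Noether's theorem, the assertion that a continuous
symmetry is generated by a current. In a quantum field theory that is not given by
a Lagrangian this is a serious problem \cite{BDL86}, and for general chiral
theories it is false (Remark \ref{rem:sharp}). We prove it for all rational chiral
theories, in the setting of vertex operator algebras. There, the currents are the
vectors $a\in V_1$ of weight one, and the charge of $a$ is its zero mode $a_0$.

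\begin{maintheorem}
\label{th:A}
Let $V$ be a strongly rational vertex operator algebra. Every derivation of $V$
is of the form $a_0$ for a unique $a\in V_1$. The automorphisms $\exp(a_0)$
generate a subgroup of finite index in $\Aut(V)$. In particular, $\Aut(V)$ is
finite if $V_1=0$.
\end{maintheorem}

No unitarity is assumed. The question whether all derivations are inner goes back
at least to the study of derivation algebras by Dong and Griess \cite{DG02}. It has
been answered for particular families, such as lattice theories \cite{DN99}, framed
theories without currents \cite{Miy04}, and affine and Virasoro theories
\cite{Qi22}. To our knowledge the general case was open, even for holomorphic $V$,
and so was the finiteness statement.

Theorem \ref{th:A} answers the two questions above. A class in $\h^4(BG,\Z)$ is
called \emph{positive} if the corresponding quadratic form on the cocharacter
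lattice of $G$ is positive definite.

\begin{maintheorem}
\label{th:B}
Let $G$ be a compact connected Lie group. Every faithful action of $G$ on a
holomorphic vertex operator algebra has a symmetry 2-group, unique up to
isomorphism. A central Lie 2-group extension of $G$ by $\B S^1$ arises in this way
if and only if its class is positive.
\end{maintheorem}

\begin{maintheorem}
\label{th:C}
Let $G$ be compact, simple and simply-connected, and let it act non-trivially by
unitary automorphisms on a unitary, strongly rational vertex operator algebra $V$.
Then there is an integer $k\geq 1$ such that the action extends to a positive
energy representation of $L\gbas^{\otimes k}$ on the Hilbert space completion of
$V$. The loop algebra acts by modes of vertex operators of $V$.
\end{maintheorem}

We specify the symmetry 2-group through its class, which is determined by the
twisted sectors of the elements of finite order (Definition \ref{def:symm}). We do
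not treat disconnected groups in Theorem \ref{th:B}, and we make no claim about
conformal nets that are not known to come from a strongly rational vertex operator
algebra.

The proof of Theorem \ref{th:A} runs as follows. A derivation $D$ can be inserted
into a trace, which twists the torus, to first order, along one of its two cycles.
We want to twist along the other cycle. The obstructions to the two twists are
modular forms, and we find that one of them is the other multiplied by the
Eisenstein series of weight two. Hence both vanish. Letting the torus degenerate,
we obtain a first order deformation of the vacuum into the twisted sector. The
deformed vacuum need not be translation invariant, and its failure to be so is a
vector $a$ of weight one. This is the current.

Section \ref{sec:voa} collects the facts about vertex operator algebras that we
use. Section \ref{sec:traces} contains the modularity argument, Section
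\ref{sec:vacuum} deforms the vacuum, and Section \ref{sec:current} extracts the
current. In Section \ref{sec:2groups} we return to 2-groups and loop groups.

Some ideas are borrowed. Twisted sectors were obtained from modular transformations
by Dong, Li and Mason \cite{DLM00}, for automorphisms of finite order. The
relations that we consider in Section \ref{sec:traces} belong to the chiral
homology of elliptic curves as studied by van Ekeren and Heluani \cite{vEH21}.
Reading off a local operator from the response of a defect to translations is a
familiar device in physics. Finally, once the currents exist, the positivity and
integrality of their level follow by known arguments, compare \cite{DM04,Hen17}.

\section{Vertex Operator Algebras}
\label{sec:voa}

Let $V=\bigoplus_{n\geq 0}V_n$ be a vertex operator algebra with vacuum $\vac$,
conformal vector $\omega$ and central charge $c$. We write
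$Y(u,y)=\sum_n u_ny^{-n-1}$.

\begin{definition}
We call $V$ \emph{strongly rational} if it is simple, self-dual, $C_2$-cofinite
and rational, and $V_0=\C\vac$. We call it \emph{holomorphic} if, in addition, $V$
is its only irreducible module.
\end{definition}

Throughout, $V$ is strongly rational. It has finitely many irreducible modules
$M$, and every weak module is a direct sum of these \cite{ABD04}. We denote by
$h_M$ the lowest weight of $M$, by $M(0)$ the corresponding weight space, and by
$M'$ the graded dual. The space $V_1$ is a Lie algebra under $[a,b]=a_0b$. We have
$L_1V_1=0$, and $a_1b=\langle a,b\rangle\vac$ defines a non-degenerate invariant
symmetric form on $V_1$ \cite{Li94}.

\begin{definition}
A \emph{derivation} of $V$ is a linear map $D\colon V\to V$ with $D\omega=0$ and
$D(u_nv)=(Du)_nv+u_nDv$ for all $u,v\in V$ and $n\in \Z$.
\end{definition}

A derivation commutes with all $L_n$ and annihilates $\vac$. For $a\in V_1$ the
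zero mode $a_0$ is a derivation.

We use three coordinates near one point,
\begin{equation*}
z,\qquad x=e^z,\qquad y=x-1,
\end{equation*}
and identify Laurent series in $z$ with Laurent series in $y$. Zhu's operators
$Y[u,z]:=Y(e^{zL_0}u,e^z-1)$ define a second vertex operator algebra structure on
$V$, isomorphic to the first \cite{Zhu96}. We denote its weight spaces by
$V_{[k]}$. A derivation of $V$ is also a derivation of the second structure. For a
Laurent series $f$ and $u\in V_d$ we put
\begin{equation}
\label{eq:product}
u_{[f]}v:=\Res_z f\,Y[u,z]v=\Res_y x^{d-1}f\,Y(u,y)v.
\end{equation}
We write $u(n):=u_{d-1+n}$ for the mode that lowers weights by $n$, and
$o(u):=u(0)$. These notations are extended linearly in $u$. Suppose that $f$ is a
rational function of $x$ with poles in $\{0,1,\infty\}$, with expansions
$\sum f_n^+x^n$ for $|x|>1$ and $\sum f^-_nx^n$ for $|x|<1$. The Jacobi identity
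on a module $M$ then says, as an identity of matrix coefficients,
\begin{equation}
\label{eq:jacobi}
Y_M(u_{[f]}v,1)=\sum_{n}\big(f_n^+\,u(n)\,Y_M(v,1)-f_n^-\,Y_M(v,1)\,u(n)\big).
\end{equation}

Let $\mathcal{F}$ be the space of rational functions of $x$ that vanish at $x=0$
and have no pole on the Riemann sphere except at $x=1$. It has the basis
$g,\partial_zg,\partial_z^2g,\dots$, where
\begin{equation*}
g:=\frac{x}{x-1},\qquad \partial_zg=-\frac{x}{(x-1)^2}.
\end{equation*}
We have $g(\infty)=1$, and the other basis elements vanish at $\infty$.

\begin{theorem}[\cite{Zhu96}; for (a) in this form see \cite{Hua05,vEH19}]
\label{th:zhualg}
\leavevmode
\begin{enumerate}[(a)]
\item Let $(W,Y_W)$ be any vertex algebra, and put
$u_{[f]}v:=\Res_zf\,Y_W(u,z)v$. The quotient $A(W)$ of $W$ by the span of the
elements $u_{[\partial_zg]}v$ is an associative algebra with product $u_{[g]}v$
and unit $\vac$.
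\item For $W=(V,Y[\,\cdot\,,z])$ this is Zhu's algebra $A(V)$. The element
$u_{[1]}v$ represents the commutator of $u$ and $v$, and $v\mapsto o(v)$ induces
an isomorphism $A(V)\cong\bigoplus_M\End M(0)$.
\end{enumerate}
\end{theorem}

If $T$ is the translation operator of $W$, then
$(Tu)_{[f]}=-u_{[\partial_zf]}$. Thus $u_{[f]}v$ represents $f(\infty)$ times the
product of $u$ and $v$ in $A(W)$, for every $f\in\mathcal F$.

Let $\varphi_0\colon V\to\C$ be the projection to $V_0=\C\vac$. It is the
character by which $A(V)$ acts on $V_0$. Hence
\begin{equation}
\label{eq:phi0}
\varphi_0\circ L_{-1}=0
\qquad\text{and}\qquad
\varphi_0(u_{[f]}v)=f(\infty)\,\varphi_0(u)\,\varphi_0(v)
\quad\text{for }f\in\mathcal F.
\end{equation}

We also need the Peter-Weyl theorem for vertex operator algebras. Let $\mathcal D$
be the space of all linear functionals $\lambda\colon V\to\C$ with the following
property: for every $u\in V$ there are integers $k,l\geq0$ such that
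\begin{equation*}
(1+y)^k\,\lambda(Y(u,y)v)\in y^l\,\C[y^{-1}]\qquad\text{for all }v\in V.
\end{equation*}

\begin{theorem}[\cite{Li02}]
\label{th:pw}
The map $\bigoplus_M M'\otimes M\to\mathcal D$ that sends $m'\otimes m$ to the
functional $v\mapsto\langle m',Y_M(v,1)m\rangle$ is a bijection.
\end{theorem}

In the notation of \cite{Li02}, the space $\mathcal D$ is
$\mathcal D_{P(-1)}(V)$. Li proves that it is a weak $V\otimes V$-module whose
irreducible submodules are given by intertwining maps, and our hypotheses make it
completely reducible.

\section{Derivations and Trace Functions}
\label{sec:traces}

From here until Theorem \ref{th:inner} we fix a derivation $D$ of $V$. We write
$\C[\eps]$ for the ring of dual numbers, so that $\eps^2=0$.

\begin{lemma}
\label{lem:DM}
Every irreducible module $M$ has a weight-preserving operator $D_M$ with
$[D_M,u_n]=(Du)_n$ for all $u$ and $n$.
\end{lemma}

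\begin{proof}
The map $u\mapsto u+\eps Du$ is a homomorphism $V\to V\otimes\C[\eps]$ of vertex
algebras that fixes $\omega$. It makes $M\otimes\C[\eps]$ a $V$-module, which is
an extension of $M$ by $\eps M$. By rationality there is a splitting
$m\mapsto m+\eps D_Mm$. That it is a module homomorphism is the claimed relation.
For $u=\omega$ the relation shows that $D_M$ preserves weights.
\end{proof}

Let $\tau$ be in the upper half plane and $q=e^{2\pi i\tau}$. We denote by
$G_{2k}$ the Eisenstein series of the lattice $2\pi i(\Z+\tau\Z)$, by $\wp$ and
$\zeta$ its Weierstrass functions, and put $R:=\C[G_4,G_6]$. The Laurent
coefficients of $\wp$ and $\zeta$ at $z=0$ lie in $R$, and $q$-expansion embeds
$R$ into $\C[[q]]$. At $q=0$ we have $\wp=\frac1{12}-\partial_zg$. The Eisenstein
series $G_2=-\frac1{12}+2q+\dots$ satisfies
\begin{equation}
\label{eq:G2}
G_2(-1/\tau)=\tau^2G_2(\tau)-\frac{\tau}{2\pi i}.
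\end{equation}
The function $P:=\zeta-G_2z$ is a function of $x$, and $P(qx)=P(x)-1$.

Let $\mathcal E$ be the free $R$-module with basis
$1,\wp,\partial_z\wp,\partial_z^2\wp,\dots$; its elements are elliptic functions.
We consider the free $R$-module $\mathcal P:=\mathcal E\otimes V\otimes V$ and
three $R$-linear maps $\mathcal P\to V\otimes R$,
\begin{align*}
\delta(f\otimes u\otimes v)&:=u_{[f]}v,\\
\delta_z(f\otimes u\otimes v)&:=(Du)_{[zf]}v,\\
\delta_\zeta(f\otimes u\otimes v)&:=(Du)_{[\zeta f]}v.
\end{align*}
We give $V_{[k]}$ weight $k$, the series $G_{2k}$ weight $2k$, and
$\partial_z^j\wp$ weight $j+2$. Then $\delta$, $\delta_z$ and $\delta_\zeta$ are
homogeneous of degrees $-1$, $-2$ and $0$, respectively.

For an irreducible module $M$ we define
\begin{equation*}
Z_M(v):=\Tr_M\big(o(v)\,q^{L_0-c/24}\big),\qquad
T_M(v):=\Tr_M\big(D_M\,o(v)\,q^{L_0-c/24}\big),
\end{equation*}
and extend both linearly over $\C[[q]]$. We will use $T_M$ only as a formal series.

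\begin{theorem}[\cite{Zhu96,DLM00}]
\label{th:modular}
\leavevmode
\begin{enumerate}[(a)]
\item The cokernel of $\delta$ is a finitely generated $R$-module.
\item The series $Z_M(v)$ converge on the upper half plane. There is an invertible
matrix $S$ such that, for all $k$ and all $v\in V_{[k]}$, the vector
$Z(v)=(Z_M(v))_M$ satisfies $Z(v)(-1/\tau)=\tau^kS\,Z(v)(\tau)$.
\end{enumerate}
\end{theorem}

The transformation law in (b) extends to all elements of $V\otimes R$ of weight
$k$. The first identity in the next lemma is Zhu's.

\begin{lemma}
\label{lem:trace}
We have $Z_M\circ\delta=0$ and
$T_M\circ\delta=Z_M\circ\delta_\zeta-G_2\cdot Z_M\circ\delta_z$.
\end{lemma}

\begin{proof}
Let $f\in\mathcal E$, and let $F$ be either $f$ or $fP$. For $|q|<|x|<|q|^{-1}$,
the function $F$ is a power series in $q$ whose coefficients are rational
functions of $x$ with poles in $\{0,1,\infty\}$. Let $F_n^+$ and $F_n^-$ in
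$\C[[q]]$ be its Laurent coefficients in the annuli $1<|x|<|q|^{-1}$ and
$|q|<|x|<1$. The equations $f(qx)=f(x)$ and $P(qx)=P(x)-1$ give
\begin{equation}
\label{eq:coeff}
q^{-n}f_n^+=f_n^-
\qquad\text{and}\qquad
q^{-n}(fP)_n^+=(fP)_n^-+f_n^-.
\end{equation}
We apply \eqref{eq:jacobi} to each power of $q$ and take the weight-preserving part:
\begin{equation}
\label{eq:zeromode}
o(u_{[F]}v)=\sum_n\big(F_n^+\,u(n)v(-n)-F_n^-\,v(-n)u(n)\big).
\end{equation}
Write $\mathrm{tr}(X):=\Tr_M(Xq^{L_0-c/24})$ and
$t_n(u,v):=\mathrm{tr}(v(-n)u(n))$. Cyclicity of the trace gives
\begin{equation}
\label{eq:cyclic}
\mathrm{tr}(u(n)X)=q^{-n}\,\mathrm{tr}(Xu(n))
\end{equation}
for every operator $X$ that raises weights by $n$. All sums below converge
$q$-adically. Indeed, for $n>0$ both $F_n^+$ and $F_{-n}^-$ are divisible by $q^n$
by \eqref{eq:coeff}, and a trace in which a mode lowering weights by $n$ acts
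first is divisible by $q^{n+h_M-c/24}$.

From \eqref{eq:zeromode} and \eqref{eq:cyclic} we get
$Z_M(u_{[F]}v)=\sum_n(q^{-n}F_n^+-F_n^-)\,t_n(u,v)$. By \eqref{eq:coeff}, this means
\begin{equation}
\label{eq:Zvalues}
Z_M(u_{[f]}v)=0
\qquad\text{and}\qquad
Z_M(u_{[fP]}v)=\sum_nf_n^-\,t_n(u,v).
\end{equation}
Next, $D_Mu(n)=(Du)(n)+u(n)D_M$ and \eqref{eq:cyclic} imply
\begin{equation*}
\mathrm{tr}\big(D_Mu(n)v(-n)\big)
=q^{-n}\,t_n(Du,v)+q^{-n}\,\mathrm{tr}\big(D_Mv(-n)u(n)\big).
\end{equation*}
When we multiply \eqref{eq:zeromode} for $F=f$ by $D_M$ and take the trace, the
terms that still contain $D_M$ cancel. What remains is
$T_M(u_{[f]}v)=\sum_nf_n^-\,t_n(Du,v)$. By \eqref{eq:Zvalues} this equals
$Z_M((Du)_{[fP]}v)$. Since $P=\zeta-G_2z$, the lemma follows.
\end{proof}

The following proposition is the central step of this paper.

\begin{proposition}
\label{prop:obstruction}
If $\xi\in\mathcal P$ satisfies $\delta\xi=0$, then $Z_M(\delta_z\xi)=0$ for all $M$.
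\end{proposition}

\begin{proof}
Since $\delta$ is homogeneous, we may assume that $\xi$ is homogeneous, of weight
$k$ say. Put $F_1:=Z(\delta_\zeta\xi)$ and $F_2:=Z(\delta_z\xi)$. By Theorem
\ref{th:modular} (b) these are holomorphic vector-valued functions with
\begin{equation*}
F_1(-1/\tau)=\tau^kSF_1(\tau),\qquad F_2(-1/\tau)=\tau^{k-2}SF_2(\tau).
\end{equation*}
As $\delta\xi=0$, Lemma \ref{lem:trace} says that $F_1=G_2F_2$. We evaluate this
equation at $-1/\tau$ and use \eqref{eq:G2}:
\begin{equation*}
\tau^kG_2(\tau)\,SF_2(\tau)
=\Big(\tau^2G_2(\tau)-\frac{\tau}{2\pi i}\Big)\tau^{k-2}\,SF_2(\tau).
\end{equation*}
Therefore $SF_2=0$, and so $F_2=0$.
\end{proof}

\section{The Twisted Vacuum}
\label{sec:vacuum}

In this section we pass to $q=0$ and deform the character $\varphi_0$. Let
$\mathcal O:=\C[[q]]$ and $K:=\C((q))$. We denote by $\delta^{\mathcal O}$ and
$\delta_z^{\mathcal O}$ the maps
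$\mathcal P\otimes_R\mathcal O\to V\otimes\mathcal O$ obtained by extension of
scalars, and we normalize the traces to $\mathcal O$-linear maps
\begin{equation*}
\bar Z_M:=q^{c/24-h_M}Z_M\colon V\otimes\mathcal O\to\mathcal O.
\end{equation*}
Modulo $q$, the map $\bar Z_M$ is the trace over $M(0)$. In particular,
$\bar Z_V$ reduces to $\varphi_0$.

\begin{lemma}
\label{lem:free}
The cokernel $N$ of $\delta^{\mathcal O}$ is a free $\mathcal O$-module.
\end{lemma}

\begin{proof}
Let $r$ be the number of irreducible modules. At $q=0$ the image of $\delta$
contains all $u_{[1]}v$ and $u_{[\partial_zg]}v$. By Theorem \ref{th:zhualg} (b),
$N/qN$ is therefore a quotient of $A(V)/[A(V),A(V)]\cong\C^r$. Since $N$ is
finitely generated by Theorem \ref{th:modular} (a), Nakayama's lemma shows that it
is generated by $r$ elements. By Lemma \ref{lem:trace} the $\bar Z_M$ define a map
$N\to\mathcal O^r$. This map is surjective modulo $q$, hence surjective. A
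surjection onto $\mathcal O^r$ from a module with $r$ generators is an isomorphism.
\end{proof}

\begin{lemma}
\label{lem:functional}
There is a linear map $\varphi\colon V\to\C$ such that, for $f=\partial_zg$ and
all $u,v\in V$,
\begin{equation}
\label{eq:functional}
\varphi(u_{[f]}v)+\varphi_0\big((Du)_{[zf]}v\big)=0.
\end{equation}
\end{lemma}

\begin{proof}
The field $K$ contains $R$, so it is flat over $R$. Thus the kernel of
$\delta\otimes_RK$ is spanned over $K$ by the kernel of $\delta$. As $\mathcal P$
is free, $\mathcal P\otimes_R\mathcal O$ is contained in $\mathcal P\otimes_RK$.
Proposition \ref{prop:obstruction} now shows that
$\bar Z_V\circ\delta_z^{\mathcal O}$ vanishes on the kernel of
$\delta^{\mathcal O}$. Hence
\begin{equation*}
\delta^{\mathcal O}\xi\longmapsto-\bar Z_V(\delta_z^{\mathcal O}\xi)
\end{equation*}
is a well-defined $\mathcal O$-linear map from the image of $\delta^{\mathcal O}$
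to $\mathcal O$. By Lemma \ref{lem:free} this image is a direct summand of
$V\otimes\mathcal O$, so the map extends to $V\otimes\mathcal O$. Let $\varphi$ be
the reduction of an extension modulo $q$. We obtain \eqref{eq:functional} by taking
$\xi=(\frac1{12}-\wp)\otimes u\otimes v$.
\end{proof}

\begin{proposition}
\label{prop:character}
There is a linear map $\varphi_1\colon V\to\C$ with $\varphi_1(\vac)=0$ such that,
for all $u,v\in V$ and $f\in\mathcal F$,
\begin{equation}
\label{eq:character}
\varphi_1(u_{[f]}v)+\varphi_0\big((Du)_{[zf]}v\big)
=f(\infty)\big(\varphi_1(u)\varphi_0(v)+\varphi_0(u)\varphi_1(v)\big).
\end{equation}
\end{proposition}

\begin{proof}
On $W:=V\otimes\C[\eps]$ we consider the $\C[\eps]$-bilinear operation
\begin{equation*}
Y_W(u,z):=Y[u,z]+\eps z\,Y[Du,z].
\end{equation*}
These fields are mutually local and satisfy the vacuum axioms. If $T$ is the
translation operator of $Y[\,\cdot\,,z]$, then
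$[T+\eps D,Y_W(u,z)]=\partial_zY_W(u,z)$. Hence $W$ is a vertex algebra. Its
product associated with $f$ is
\begin{equation}
\label{eq:twistedproduct}
u_{[f]}v+\eps\,(Du)_{[zf]}v.
\end{equation}
By Theorem \ref{th:zhualg} (a) we obtain an associative $\C[\eps]$-algebra
$A:=A(W)$ with $A/\eps A=A(V)$. Lemma \ref{lem:functional} and \eqref{eq:phi0} say
that $\varphi_0+\eps\varphi$ descends to a $\C[\eps]$-linear map
$\Phi\colon A\to\C[\eps]$.

The summand $\End V_0=\C$ of $A(V)$ is cut out by a central idempotent. We lift it
to an idempotent $e\in A$. The space $(1-e)Ae$ lies in $\eps A$, hence it lies in
$\eps(1-e)Ae\subseteq\eps^2A=0$. The same holds for $eA(1-e)$, so $e$ is central.
By Nakayama's lemma $Ae=\C[\eps]e$. Since $\Phi(e)\equiv1$ modulo $\eps$, we have
$\Phi(\eps e)=\eps\neq0$, so that $Ae$ is free of rank one.

Thus $we=\chi(w)e$ defines a unital homomorphism $\chi\colon A\to\C[\eps]$ that
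lifts $\varphi_0$. Write $\chi=\varphi_0+\eps\varphi_1$ on $V$. For
$f\in\mathcal F$ the element \eqref{eq:twistedproduct} represents $f(\infty)$ times
the product of $u$ and $v$. Applying $\chi$ and comparing coefficients of $\eps$
gives \eqref{eq:character}.
\end{proof}

\section{The Noether Current}
\label{sec:current}

The response of the twisted vacuum to translations is the functional
\begin{equation*}
\psi:=\varphi_1\circ L_{-1}.
\end{equation*}
We first show that it satisfies \emph{untwisted} relations.

\begin{lemma}
\label{lem:psi}
\leavevmode
\begin{enumerate}[(a)]
\item For $v\in V_d$ we have $\psi(v)=-d\,\varphi_1(v)$.
\item If $f\in\mathcal F$ vanishes to second order at $x=0$, then
$\psi(u_{[f]}v)=f(\infty)\,\varphi_0(u)\,\psi(v)$ for all $u,v\in V$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $f=x/y^2$, formula \eqref{eq:product} gives $v_{[f]}\vac=(L_{-1}+d)v$ and
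$(Dv)_{[zf]}\vac=Dv$. Since $f(\infty)=0$ and $\varphi_0(Dv)=0$, the claim follows
from \eqref{eq:character}.

(b) Let $u\in V_d$. For a Laurent series $F$ put $\tilde F:=\partial_xF+(d-1)F/x$.
From $[L_{-1},Y(u,y)]=\partial_yY(u,y)$ and \eqref{eq:product} we get
\begin{equation}
\label{eq:translate}
L_{-1}(u_{[F]}v)=u_{[F]}L_{-1}v-u_{[\tilde F]}v.
\end{equation}
By the assumption on $f$, both $\tilde f$ and $f/x$ lie in $\mathcal F$ and vanish
at $\infty$. We apply $\varphi_1$ to \eqref{eq:translate} for $F=f$, and use
\eqref{eq:character} together with $\varphi_0(L_{-1}v)=0$:
\begin{equation*}
\psi(u_{[f]}v)=f(\infty)\varphi_0(u)\psi(v)
-\varphi_0\big((Du)_{[zf]}L_{-1}v\big)+\varphi_0\big((Du)_{[z\tilde f]}v\big).
\end{equation*}
For $F=zf$ we have $\tilde F=z\tilde f+f/x$. Applying $\varphi_0$ to
\eqref{eq:translate} for this $F$, with $Du$ in place of $u$, gives
\begin{equation*}
0=\varphi_0\big((Du)_{[zf]}L_{-1}v\big)-\varphi_0\big((Du)_{[z\tilde f]}v\big)
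-\varphi_0\big((Du)_{[f/x]}v\big).
\end{equation*}
The last term vanishes by \eqref{eq:phi0}. Adding the two equations proves (b).
\end{proof}

\begin{lemma}
\label{lem:vector}
There is $a\in V_1$ with $\psi(v)=\varphi_0(Y(v,1)a)$ for all $v\in V$.
\end{lemma}

\begin{proof}
Let $u\in V_d$. Lemma \ref{lem:psi} (b) for $f=x^2y^{-j}$, $j\geq3$, says that
$(1+y)^{d+1}\psi(Y(u,y)v)$ contains no power of $y$ beyond the first. Hence
$\psi\in\mathcal D$. By Theorem \ref{th:pw}, $\psi$ corresponds to a finite sum
$\sum_im_i'\otimes m_i$. We may take the $m_i$ to be linearly independent and the
$m'_i$ to be non-zero, with $m_i\in M_i$ and $m_i'\in M_i'$ for irreducible
modules $M_i$.

Fix $n\geq0$. For every $l$ there is $f\in\mathcal F$ with $f=O(x^l)$ at $0$ and
$f=x^{-n}+O(x^{-l})$ at $\infty$. If $l$ is large, \eqref{eq:jacobi} gives
\begin{equation*}
\psi(u_{[f]}v)=\sum_i\big\langle m_i'\circ u(-n),\,Y_{M_i}(v,1)m_i\big\rangle.
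\end{equation*}
We compare this with Lemma \ref{lem:psi} (b) and use the injectivity in Theorem
\ref{th:pw}. The result is
\begin{equation*}
m'_i\circ u(-n)=0\quad\text{for }n>0,\qquad m_i'\circ o(u)=\varphi_0(u)\,m'_i,
\end{equation*}
for all $u$. An irreducible module is spanned by the images of its lowest weight
space under the modes $u(-n)$. So the first equation says that $m'_i$ is supported
on $M_i(0)$. By Theorem \ref{th:zhualg} (b), the second equation then forces
$M_i=V$ and $m_i'\in\C\varphi_0$. This proves the formula for some $a\in V$.

It remains to determine the weight of $a$. For $v\in V_d$, Lemma \ref{lem:psi} (a)
gives
\begin{equation*}
\psi\big((L_{-1}+L_0)v\big)=-(d+1)\psi(v)+d\,\psi(v)=-\psi(v).
\end{equation*}
On the other hand $Y((L_{-1}+L_0)v,1)=[L_0,Y(v,1)]$, so the left hand side equals
$-\varphi_0(Y(v,1)L_0a)$. By injectivity in Theorem \ref{th:pw}, $L_0a=a$.
\end{proof}

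Putting these steps together, we arrive at:

\begin{theorem}
\label{th:inner}
The derivation $D$ equals $a_0$.
\end{theorem}

\begin{proof}
By \eqref{eq:product} we have $a_{[1]}=a_0$ and
$a_{[z]}=\sum_{n\geq1}\frac{(-1)^{n-1}}{n}a_n$. Put
$\varphi_1^a:=-\varphi_0\circ a_{[z]}$. The commutator formula for
$Y[\,\cdot\,,z]$ gives
\begin{equation*}
a_{[z]}(u_{[f]}v)=(a_{[z]}u)_{[f]}v+u_{[f]}(a_{[z]}v)+(a_0u)_{[zf]}v.
\end{equation*}
Together with \eqref{eq:phi0},this shows that \eqref{eq:character} holds with $(a_0,\varphi_1^a)$ in place of
$(D,\varphi_1)$.

We claim that $\varphi_1^a=\varphi_1$. Both vanish on $V_0$. For $v\in V_d$ with
$d\geq1$, Lemmas \ref{lem:psi} (a) and \ref{lem:vector} and skew-symmetry give
\begin{equation*}
\varphi_1(v)=-\frac1d\,\varphi_0\big(Y(v,1)a\big)
=-\frac1d\,\varphi_0\big(Y(a,-1)v\big)
=\frac{(-1)^d}{d}\,\varphi_0(a_dv)=\varphi_1^a(v).
\end{equation*}

Now let $u\in V_d$ and $w:=(D-a_0)u\in V_d$. Subtracting the two versions of
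\eqref{eq:character} yields $\varphi_0(w_{[zf]}v)=0$ for all $f\in\mathcal F$ and
$v\in V$. For $v\in V_m$ we have $\varphi_0(Y(w,y)v)=\gamma\,y^{-d-m}$ with a
constant $\gamma$. Taking $f=xy^{-j}$ we get
\begin{equation*}
\gamma\cdot\Res_y\,y^{-d-m-j}(1+y)^d\log(1+y)=0\qquad\text{for all }j\geq1.
\end{equation*}
The power series $(1+y)^d\log(1+y)$ is not a polynomial, so $\gamma=0$. By
skew-symmetry, $\varphi_0(v_nw)=0$ for all $v$ and $n$. The vectors $v_nw$ span the
ideal generated by $w$, which therefore does not contain $\vac$. Since $V$ is
simple, $w=0$.
\end{proof}

For the uniqueness of the current, and again in Section \ref{sec:2groups}, we use
Li's spectral flow.

\begin{theorem}[\cite{Li96,Li97}]
\label{th:flow}
Let $\xi\in V_1$ be such that $\xi_0$ is diagonalizable with eigenvalues in
$\frac1n\Z$. For an irreducible module $M$, the operators
\begin{equation*}
Y_M\Big(y^{\xi_0}\exp\Big(-\sum_{j\geq1}\frac{\xi_j}{j}(-y)^{-j}\Big)v,\;y\Big)
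\end{equation*}
define on the vector space $M$ an irreducible weak module $M^\xi$, twisted by
$\exp(-2\pi i\xi_0)$. It is untwisted if $n=1$, and then
$(M^{i\xi})^{j\xi}=M^{(i+j)\xi}$ for $i,j\in\Z$. On $M^\xi$ the operator $L_0$ acts
as $L_0+\xi_0+\frac12\langle\xi,\xi\rangle$. If $b\in V_1$ commutes with $\xi$,
then $b_0$ acts as $b_0+\langle\xi,b\rangle$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:A}]
Existence of the current is Theorem \ref{th:inner}. Suppose that $a\in V_1$ has
$a_0=0$. For $j\in\Z$ the irreducible module $V^{ja}$ has lowest weight space
$\C\vac$, on which $b_0$ acts by $j\langle a,b\rangle$ for every $b\in V_1$. There
are only finitely many irreducible modules, so $\langle a,b\rangle=0$ for all $b$,
and $a=0$.

Being $C_2$-cofinite, $V$ is finitely generated \cite{GN03}. Hence $\Aut(V)$ is a
linear algebraic group whose Lie algebra consists of derivations \cite{DG02}. Its
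identity component has finite index, and by Theorem \ref{th:inner} it is generated
by the $\exp(a_0)$.
\end{proof}

\begin{remark}
\label{rem:sharp}
Rationality cannot be dropped. The rotations of a free boson of rank at least two
are not generated by currents. Neither does $C_2$-cofiniteness suffice: the triplet
algebras $\mathcal W(p)$ have no currents, and their automorphism group is
$\mathrm{PSL}_2(\C)$ \cite{ALM13}.
\end{remark}

\section{The Symmetry 2-Groups}
\label{sec:2groups}

Let $G$ be a compact connected Lie group with Lie algebra $\mathfrak g$. We choose
a maximal torus with Lie algebra $\mathfrak t$, and denote by
$\Lambda:=\{\xi\in i\mathfrak t\mid\exp(2\pi i\xi)=1\}$ the cocharacter lattice.
Restriction to the torus identifies $\h^4(BG,\Z)$ with the group of Weyl-invariant
quadratic forms $Q\colon\Lambda\to\Z$, see \cite{Hen17}. For $G$ simple and
simply-connected we choose signs so that the basic gerbe corresponds to the
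positive generator.

Suppose that $G$ acts continuously and faithfully on $V$ by automorphisms. By
Theorem \ref{th:A}, the derivative of the action is given by a unique injective Lie
algebra homomorphism
\begin{equation}
\label{eq:currents}
\mathfrak g_\C\to V_1,
\end{equation}
which we treat as an inclusion. We put $Q_V(\xi):=\frac12\langle\xi,\xi\rangle$ for
$\xi\in\Lambda$. This form is Weyl-invariant.

\begin{proposition}
\label{prop:positive}
The form $Q_V$ is rational and positive definite. If $V$ is holomorphic, it takes
values in $\Z$.
\end{proposition}

\begin{proof}
Let $0\neq\xi\in\Lambda$. The modules $V^{j\xi}$, $j\in\Z$, are untwisted and
irreducible, so two of them are isomorphic. Hence there is $m\geq1$ with
$V^{jm\xi}\cong V$ for all $j$. If $V$ is holomorphic we can take $m=1$. By Theorem
\ref{th:flow}, for every eigenvalue $\lambda$ of $\xi_0$ on $V_d$,
\begin{equation}
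\label{eq:bound}
d+jm\lambda+j^2m^2Q_V(\xi)\in\Z_{\geq0}\qquad\text{for all }j\in\Z.
\end{equation}
For $d=\lambda=0$ this gives $m^2Q_V(\xi)\in\Z_{\geq0}$. The action is faithful, so
some $\lambda$ is non-zero, and then \eqref{eq:bound} excludes $Q_V(\xi)=0$. A
rational quadratic form that is positive on all non-zero lattice vectors is
positive definite.
\end{proof}

Now let $V$ be holomorphic. For an automorphism $\sigma$ of finite order $n$ there
is a unique irreducible $\sigma$-twisted module \cite{DLM00}. Its weights lie in
$\rho+\frac1n\Z$ for some $\rho\in\frac1{n^2}\Z$, and
\begin{equation*}
t(\sigma):=n^2\rho\bmod n
\end{equation*}
is called the \emph{type} of $\sigma$ \cite{vEMS20}. It is the anomaly of the
cyclic group generated by $\sigma$. We regard it as an element of
$\h^4(B\Z/n,\Z)\cong\Z/n$, where the generator is the square of the first Chern
class of the standard character. The definition of the type makes no reference to
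currents.

\begin{definition}
\label{def:symm}
A central Lie 2-group extension of $G$ by $\B S^1$ is a \emph{symmetry 2-group}
for the action of $G$ on $V$ if the following holds. For every $\sigma\in G$ of
finite order $n$, the pullback of its class along $\Z/n\to G$, $1\mapsto\sigma$, is
$t(\sigma)$.
\end{definition}

\begin{proof}[Proof of Theorem \ref{th:B}]
Every element of order $n$ in $G$ is conjugate to one of the form
$\sigma=\exp(2\pi i\xi/n)$ with $\xi\in\Lambda$. A class $Q$ pulls back along this
element to $Q(\xi)\bmod n$. If $\xi$ is primitive, then $\exp(2\pi i\xi/n)$ has
order $n$ for every $n$, so these pullbacks determine $Q$. Extensions are
classified by their classes \cite{SP11}, and uniqueness follows.

By Proposition \ref{prop:positive}, $Q_V$ is a positive class in $\h^4(BG,\Z)$. We
check that it has the required pullbacks. For $\xi\neq0$, condition
\eqref{eq:bound} with $m=1$ implies $\lambda^2\leq4dQ_V(\xi)+Q_V(\xi)^2$. Therefore
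the weights of $V^{-\xi/n}$ are bounded below and have finite multiplicities. So
$V^{-\xi/n}$ is the irreducible $\sigma$-twisted module. Its weights lie in
$Q_V(\xi)/n^2+\frac1n\Z$, and hence $t(\sigma)=Q_V(\xi)\bmod n$. This proves
existence and positivity.

Conversely, let $Q$ be a positive class, and let $B$ be the invariant bilinear form
on $\mathfrak g_\C$ with $B(\xi,\xi)=2Q(\xi)$. Write
$G=(T\times\prod_iG_i)/F$, where $T$ is a torus, the $G_i$ are simple and
simply-connected, and $F$ is finite and central. On the Lie algebra of $G_i$ the
form $B$ is $k_i$ times the basic form, for an integer $k_i\geq1$. We embed $G_i$
with Dynkin index one into a simply-laced, simply-connected group $S_i$, so that
the center is mapped into the center. If $G_i$ is simply-laced we take $S_i=G_i$,
and otherwise we use
\begin{equation*}
\mathrm{Spin}(2l+1)\subset\mathrm{Spin}(2l+2),\quad
\mathrm{Sp}(l)\subset\mathrm{SU}(2l),\quad
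\mathrm F_4\subset\mathrm E_6,\quad
\mathrm G_2\subset\mathrm{Spin}(8).
\end{equation*}
The diagonal maps $G_i\to S_i^{k_i}$ then embed $G$ into
\begin{equation*}
G':=\Big(T\times\prod_iS_i^{k_i}\Big)\Big/F.
\end{equation*}
Let $B'$ be the form that equals $B$ on the Lie algebra of $T$ and the basic form
on each factor $S_i$. It restricts to $B$. For a maximal torus of $G'$ containing
that of $G$, the cocharacter lattice $\Lambda'$ is generated by $\Lambda$ and the
coroots $\alpha^\vee$ of $G'$. We have $B'(\alpha^\vee,\alpha^\vee)=2$ and
$B'(\xi,\alpha^\vee)=\alpha(\xi)\in\Z$ for $\xi\in\Lambda'$. Thus $\Lambda'$ is an
even, positive definite lattice.

By \cite{Nik79} it embeds primitively into an even, positive definite, unimodular
lattice $L$. The lattice vertex operator algebra $V_L$ is holomorphic
\cite{Don93}. Its currents associated with $\Lambda'\otimes\C$ and with the vectors
$\alpha^\vee\in L$ span a copy of $\mathfrak g'_\C$, on which
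$\langle\cdot,\cdot\rangle=B'$. So the universal cover of $G'$ acts on $V_L$, with
discrete and hence central kernel. For $\xi\in\Lambda'\otimes\mathbb R$, the
element $\exp(2\pi i\xi)$ acts trivially if and only if $\xi$ pairs integrally with
$L$. As $L$ is unimodular and $\Lambda'$ is primitive, this means
$\xi\in\Lambda'$. Hence $G'$ acts faithfully, and so does $G$. By construction
$Q_{V_L}=Q$.
\end{proof}

For $G=\mathrm{Spin}(n)$ with $n\geq5$, the group $\h^4(BG,\Z)$ has two generators.
Theorem \ref{th:B} says that the string 2-group belonging to the basic gerbe is the
symmetry 2-group of a holomorphic theory. The one belonging to the dual gerbe is
not, and neither is the trivial extension.

We finish with the loop group. In a unitary vertex operator algebra there is an
antilinear involution $\Theta$ such that the adjoint of $a_n$ is $-(\Theta a)_{-n}$
for all $a\in V_1$ \cite{CKLW18}.

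\begin{proof}[Proof of Theorem \ref{th:C}]
Since $G$ is simple, the action has finite kernel, and Theorem \ref{th:A} provides
the inclusion \eqref{eq:currents}. The form $\langle\cdot,\cdot\rangle$ restricts
to $k$ times the basic form, and $k>0$ by Proposition \ref{prop:positive} applied
to the image of $G$. The modes of $a,b\in\mathfrak g_\C$ satisfy
\begin{equation*}
[a_m,b_n]=[a,b]_{m+n}+m\,\langle a,b\rangle\,\delta_{m+n,0},
\end{equation*}
so that $V$ is a module of level $k$ over the affine Lie algebra of $\mathfrak g$.

For $a\in\mathfrak g$ the operator $a_0$ is skew-adjoint, because $G$ acts
unitarily. Thus $(\Theta a)_0=a_0$, and uniqueness in Theorem \ref{th:A} gives
$\Theta a=a$. The affine module $V$ is therefore unitary, and its energy is bounded
below. It follows that $k$ is an integer and that $V$ is an orthogonal sum of
integrable highest weight modules of level $k$. These integrate to positive energy
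representations of the level $k$ central extension of $LG$ \cite{GW84,PS86}. That
extension is $L\gbas^{\otimes k}$ with the Mickelsson product
\cite{Mic87,Wal12}. The constant loops are generated by the zero modes, so they
act by the given action of $G$.
\end{proof}

The extension $L\gbas^{\otimes k}$ is the input of the regression procedure in
\cite{Wal12}, which turns it into a strict model of the 2-group with class $k$. If
$V$ is holomorphic and the action is faithful, the proof of Theorem \ref{th:B}
shows that this is the symmetry 2-group of $V$. In this situation the symmetry
2-group is thus always the regression of a loop group extension that acts on the
theory.

\end{document}
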